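\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\vep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\un}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}

\title[White noise dispersion on compact surfaces]
{Cubic nonlinear Schr\"odinger equation with white noise dispersion on compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that white noise dispersion prevents blow-up for the cubic Schr\"odinger equation on
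every compact surface, with or without boundary: $H^1$ data of any mass give almost surely
global solutions. On rectangular tori we obtain global well posedness in $H^s$ for all $s>0$,
path by path, for the cubic equation in dimension two and the quintic equation in dimension
one. We deduce that a rapidly varying smooth dispersion delays blow-up with high probability.
\end{abstract}

\maketitle

\section{Introduction}

Waves confined to a bounded region, or subject to periodic conditions, lead to the nonlinear
Schr\"odinger equation on a compact Riemannian manifold $M$. In dimension $d$, the equation
with the mass critical power is
$$
i\partial_tu+\Delta u+\mu|u|^{4/d}u=0,\qquad \mu=\pm1 .
$$
It is quintic on the circle and cubic on a surface. In both cases it is locally well posed in
$H^1$ (see \cite{BGT1}, and \cite{An}, \cite{BSS1} when there is a boundary). Conservation of
energy makes the solutions global if $\mu=-1$ or if the mass is small. On tori the local theory
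extends to $H^s$ for all $s>0$ (\cite{Bo}, \cite{BD}). On the square torus, Herr and Kwak
\cite{HK1}, \cite{HK2} proved that these rough solutions are global if $\mu=-1$, and below the
mass of the ground state if $\mu=1$.

For $\mu=1$ and larger mass, some solutions blow up in finite time. This happens on the circle
\cite{OT}, and on plane domains and flat tori \cite{BGT2}.

The picture changes when the Laplacian is multiplied by a white noise in time. This model comes
from optical fibers with random dispersion, and was studied in \cite{Ma} and \cite{dBD}.
Debussche and Tsutsumi \cite{DT} discovered that on the real line the noise suppresses blow-up
for the quintic equation. Their idea is to expand a quartic space-time quantity in Fourier
variables and to average the phases, using $\E e^{i\Omega\beta_t}=e^{-t\Omega^2/2}$ for a
Brownian motion $\beta$. The resulting Strichartz estimate contains a positive power of the
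length of the time interval, so that the mass controls the local existence time. Pathwise
versions and extensions in Euclidean space are due to Chouk and Gubinelli \cite{CG}, Duboscq and
R\'eveillac \cite{DR}, and Robert (see \cite{Ro} and the companion work described there).

Much less is known on compact manifolds. On the circle, solutions are global in $L^2$ for the
cubic equation \cite{CG} and for lower powers \cite{St}. At the critical power the known results
point the other way. Stewart \cite{St} showed that the periodic quintic equation is analytically
ill posed in $L^2$ in spite of the noise. Robert showed that the noise does not enlarge the range
of Strichartz exponents, and left open in \cite{Ro} whether any regularization remains for
resonant equations such as these. To our knowledge, global existence for large data at the
critical power has not been established on any compact manifold, for either sign of $\mu$.

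There are two obstacles. First, Strichartz estimates on a compact manifold lose derivatives, so
the local existence time is no longer a function of the mass. Second, the noise destroys the
conservation of energy, so that no norm stronger than $L^2$ is known to stay bounded.

In this paper we prove global existence on all compact surfaces, and in all Sobolev spaces of
positive order on tori. Like \cite{DT}, we average over the noise, but we treat a different quantity, the rate of
change of the kinetic energy. This rate is the derivative of the potential energy along the free
flow. Averaging the phases removes that derivative, and the gain pays for the loss in the
Strichartz estimates.

Several ingredients are borrowed. The averaged rate is used as a corrector, as in the
perturbed test function method \cite{PSV}, which was applied to Schr\"odinger systems in
\cite{dBG}. Time intervals whose length depends on the frequency come from \cite{BGT1} and
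\cite{KT}. On tori we use the $I$-method \cite{CKSTT}, which was brought to modulated equations
in \cite{CGLLO}, and the function spaces of \cite{HHK}, \cite{HTT}. The pathwise use of the
occupation measure follows \cite{CG} and \cite{Ro}, and we claim no novelty for the local theory.

\section{Preliminaries and main results}

Throughout, $M$ is either a smooth compact Riemannian surface or a circle, and $d$ is its
dimension. If $M$ has a boundary, $\Delta$ is the Dirichlet or the Neumann Laplacian. We put
$p=2+4/d$ and $F(u)=|u|^{p-2}u$, and we study
\begin{equation}\label{eq}
i\,du+\Delta u\circ d\beta+\mu F(u)\,dt=0,\qquad u(0)=u_0 .
\end{equation}
Here $\mu=\pm1$, $\beta$ is a real Brownian motion for a filtration $(\F_t)$, and $\circ$ is the
Stratonovich product. With $S(t,r)=e^{i(\beta_t-\beta_r)\Delta}$, the equation is understood in
the mild form
\begin{equation}\label{mild}
u(t)=S(t,0)u_0+i\mu\int_0^tS(t,r)F(u(r))\,dr ,
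\end{equation}
which makes sense for any continuous function $\beta$.

We write $\|\cdot\|_q$ for the norm of $L^q(M)$ and $\langle f,g\rangle=\int_Mf\bar g$. The space
$H^s$ is the domain of $(1-\Delta)^{s/2}$, with norm $\|(1-\Delta)^{s/2}\cdot\|_2$, so it includes
the boundary condition. For $\la=1,2,4,\dots$, we denote by $P_\la$ the spectral projector of
$(1-\Delta)^{1/2}$ on $[\la,2\la)$.

Our first result holds in any two dimensional geometry.

\begin{Theorem}\label{t1}
Let $M$ be a compact surface, with or without boundary, let $\mu=\pm1$ and $u_0\in H^1$. Then
\eqref{eq} has a unique adapted solution with paths almost surely in
$C(\R^+;H^1)\cap L^3_{loc}(\R^+;L^\infty)$. Its $L^2$ norm is constant, and
$$
\limsup_{t\to\infty}\frac1t\log\big(1+\|u(t)\|_{H^1}\big)\le C\quad a.s.,
$$
where $C$ depends only on $M$ and $\|u_0\|_2$.
\end{Theorem}

On tori the data may be much rougher, and only the following property of the path is used.

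\begin{Hypothesis}\label{hyp}
The function $\beta$ is continuous, $\beta_0=0$, and $\beta$ has a local time $\ell\ge0$:
$$
\int_0^tf(\beta_r)\,dr=\int_\R f(y)\ell(t,y)\,dy\quad\text{for all Borel }f\ge0 .
$$
For each $T>0$ there are $\alpha\in(0,1)$ and $C$ such that
$|\ell(t,y)-\ell(t,y')|\le C|y-y'|^\alpha$ for all $t\le T$ and $y,y'\in\R$.
\end{Hypothesis}

Almost every Brownian path has this property \cite[Chapter VI]{RY}. So does almost every
fractional Brownian path, for any Hurst index \cite{GH}. The spaces $Y^s$ in the next statement
are defined in Section \ref{s3}.

\begin{Theorem}\label{t2}
Let $M$ be a circle or a two dimensional rectangular torus with arbitrary side lengths, let
$\mu=\pm1$, and let $\beta$ satisfy Hypothesis \ref{hyp}. For every $s>0$ and every $u_0\in H^s$,
equation \eqref{mild} has a unique solution $u\in C(\R^+;H^s)$ which belongs to $Y^s([0,T])$ for
all $T$. Its $L^2$ norm is constant, and $u_0\mapsto u$ is locally Lipschitz from $H^s$ to
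$C([0,T];H^s)$.
\end{Theorem}

\begin{Remark}
For Brownian motion, the exceptional set in Theorem \ref{t2} does not depend on $u_0$. Some
continuity of the local time is needed: for $\beta_t=t$ it is bounded, and blow-up occurs. The
value $s=0$ is where the analytic ill posedness of \cite{St} takes place, and we prove nothing
there. On a general surface we do not go below $H^1$.
\end{Remark}

As in \cite{dBD} and \cite{DT}, global existence has a consequence for smooth random dispersion.
The typical example is $\beta^k_t=k^{-1}\int_0^{k^2t}m(r)\,dr$, where $m$ is a centered
stationary process satisfying the invariance principle.

\begin{Theorem}\label{t3}
Let $M$ be a compact surface, $u_0\in H^2$ and $T>0$. Let $\beta^k$ be continuous processes which
converge in distribution to $\beta$ in $C([0,T])$. Let $u_k$ be the maximal $H^2$ solution of
\eqref{mild} with $\beta^k$ in place of $\beta$, and let $A_k$ be the event that it exists on
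$[0,T]$. Then $\PP(A_k)\to1$, and $u_k\un_{A_k}$ converges in distribution in $C([0,T];H^2)$ to
the solution of \eqref{eq}.
\end{Theorem}

Both global results rest on one identity. Define
$$
\Phi(\vp)=\frac2p\|\vp\|_p^p,\qquad G(\vp)=2\re\langle\nabla\vp,i\nabla F(\vp)\rangle .
$$
We shall see that $\mu G(u)$ is the time derivative of $\|\nabla u\|_2^2$. On the other hand, for
$\vp\in H^2$ we have $G(\vp)=2\re\langle i\Delta\vp,F(\vp)\rangle$, and hence
\begin{equation}\label{flux}
G(e^{iy\Delta}\vp)=\frac{d}{dy}\Phi(e^{iy\Delta}\vp).
\end{equation}

\section{The linear flow and Strichartz estimates with loss}\label{s3}

We start from two known deterministic estimates. On a torus, $P_\CC$ denotes the Fourier
projector on a cube $\CC\subset\R^d$.

\begin{Proposition}\label{det}
{\rm (i)} On a compact surface, for all dyadic $\la$,
\begin{equation}\label{semi}
\int_0^{1/\la}\|e^{iy\Delta}P_\la\vp\|_6^3\,dy\le C\la^{1/3}\|P_\la\vp\|_2^3 .
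\end{equation}
{\rm (ii)} Let $M$ be as in Theorem \ref{t2} and let $\vep,B>0$. For every cube $\CC$ of side
$\la\ge1$,
\begin{equation}\label{torus}
\begin{aligned}
\|e^{iy\Delta}P_\CC\vp\|_{L^p([-B,B]\times M)}&\le C\la^\vep\|P_\CC\vp\|_2,\\
\|e^{iy\Delta}\vp\|_{L^p([-B,B]\times M)}&\le C\|\vp\|_{H^\vep}.
\end{aligned}
\end{equation}
\end{Proposition}

Without boundary, \eqref{semi} holds even without the factor $\la^{1/3}$ \cite{BGT1}. With a
boundary, the semiclassical estimate of \cite[Section 2]{BSS2} states, for both boundary
conditions, that
$$
\|e^{iy\Delta}P_\la\vp\|_{L^q(0,1/\la;L^r)}\le C\la^{1-\frac2q-\frac2r}\|P_\la\vp\|_2
\quad\text{if }\ \frac3q+\frac2r\le1,\ r<\infty .
$$
The choice $(q,r)=(9/2,6)$ and H\"older's inequality give \eqref{semi}. The first bound in
\eqref{torus} is proved in \cite{Bo} and \cite{BD} for cubes centered at the origin, and extends
to all cubes by Galilean invariance. The second follows by dyadic summation.

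Let $M$ now be a surface. For $N\ge1$ we use the norm
$$
[\vp]_N=\|\vp\|_2+\sup_\la\,(\la/N)^{1/2}\|P_\la\vp\|_2 ,
$$
which is invariant under $e^{iy\Delta}$.

\begin{Lemma}\label{window}
If $N\ge1$ and $L\ge1/N$, then
$$
\int_\R e^{-|y|/L}\|e^{iy\Delta}\vp\|_6^3\,dy\le CLN^{4/3}[\vp]_N^3 .
$$
\end{Lemma}

\begin{proof}
By \eqref{semi}, the $L^3_yL^6_x$ norm of $e^{iy\Delta}P_\la\vp$ on an interval of length $1/N$ is
at most $C\la^{1/9}\max(1,\la/N)^{1/3}\|P_\la\vp\|_2$. This is bounded by $C\la^{1/9}[\vp]_N$ if
$\la\le N$, and by $CN^{1/9}(\la/N)^{-1/18}[\vp]_N$ if $\la>N$. The sum over $\la$ is at most
$CN^{1/9}[\vp]_N$. We take the cube and add the contributions of the intervals $[j/N,(j+1)/N]$,
using $\sum_je^{-|j|/(NL)}\le CNL$.
\end{proof}

We use the Brownian resolvent in the form
\begin{equation}\label{average}
\E\int_0^\infty e^{-t/(2L^2)}f(\beta_t)\,dt=L\int_\R e^{-|y|/L}f(y)\,dy .
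\end{equation}
Indeed, for $f(y)=e^{i\Omega y}$ both sides equal $2L^2/(1+L^2\Omega^2)$, so the two measures in
\eqref{average} have the same Fourier transform.

\begin{Proposition}\label{mean}
Let $M$ be a surface, $N\ge1$, $r\ge0$, and let $\vp$ be $\F_r$-measurable. Then
$$
\E\int_r^{r+N^{-2}}\|S(t,r)\vp\|_6^3\,dt\le CN^{-2/3}\,\E[\vp]_N^3 .
$$
\end{Proposition}

\begin{proof}
Condition on $\F_r$ and bound the indicator of the time interval by $2e^{-N^2(t-r)/2}$. Then apply
\eqref{average} and Lemma \ref{window} with $L=1/N$.
\end{proof}

\begin{Remark}
For $\beta_t=t$, the integral above is of order one when $\vp$ is concentrated at scale $1/N$. The
Brownian path covers a distance $1/N$ during the time $N^{-2}$, and this produces the small
factor. It is the counterpart of the gain found in \cite{DT}.
\end{Remark}

We also need pathwise estimates. Assume Hypothesis \ref{hyp} and fix $T$. In the rest of this
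section constants may depend on $\beta$ and $T$. For $I=[a,b]\subset[0,T]$, the function
$\ell_I=\ell(b,\cdot)-\ell(a,\cdot)$ is nonnegative and has integral $|I|$. It is $\alpha$-H\"older
uniformly in $I$, and is supported in $[-B,B]$ with $B=\sup_{[0,T]}|\beta|$. If it takes the value
$z$, it exceeds $z/2$ on an interval of length $cz^{1/\alpha}$. Therefore
\begin{equation}\label{lt}
\|\ell_I\|_\infty\le C|I|^\gamma,\qquad \gamma=\frac\alpha{1+\alpha}.
\end{equation}

\begin{Proposition}\label{pathsurf}
Let $M$ be a surface and $u(t)=S(t,a)\vp+\int_a^tS(t,r)f(r)\,dr$. Then
$$
\|u\|_{C(I;H^1)}+\|u\|_{L^3(I;L^\infty)}\le C\big(\|\vp\|_{H^1}+\|f\|_{L^1(I;H^1)}\big).
$$
\end{Proposition}

\begin{proof}
The heat semigroup satisfies $\|e^{t\Delta}\|_{L^6\to L^\infty}\le Ct^{-1/6}$ for $t\le1$. Hence
$\|\psi\|_\infty\le C\|(1-\Delta)^{1/4}\psi\|_6$. Lemma \ref{window} with $N=L=1$, applied to
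$(1-\Delta)^{1/4}\psi$, then gives
$$
\int_I\|e^{i\beta_t\Delta}\psi\|_\infty^3\,dt
=\int_{-B}^B\ell_I(y)\|e^{iy\Delta}\psi\|_\infty^3\,dy\le C\|\psi\|_{H^1}^3 .
$$
We conclude by unitarity and Minkowski's inequality.
\end{proof}

Let $M$ finally be a torus. For a right continuous function $v$ on $I$ with values in a Hilbert
space $\mathcal H$, set
$$
\|v\|_{V^2(I;\mathcal H)}^2=\sup_{t\in I}\|v(t)\|^2+\sup_{t_0<\dots<t_n}\sum_k\|v(t_{k+1})-v(t_k)\|^2 .
$$
Given a positive function $\omega$ on $[1,\infty)$, and with $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$,
we define
$$
\|u\|_{Y^\omega(I)}^2=\sum_\xi\omega(\langle\xi\rangle)^2
\big\|e^{i|\xi|^2\beta}\hat u(\cdot,\xi)\big\|_{V^2(I;\mathbb C)}^2 .
$$
Similarly, $\|\vp\|_{H^\omega}^2=\sum_\xi\omega(\langle\xi\rangle)^2|\hat\vp(\xi)|^2$. We write
$Y^s$ when $\omega(r)=r^s$. Bounded Fourier multipliers act boundedly on these spaces, and
$\sum_\CC\|P_\CC u\|_{Y^0}^2=\|u\|_{Y^0}^2$ for any partition into cubes.

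\begin{Proposition}\label{pathtorus}
Let $\vep>0$, $v=e^{-i\beta\Delta}u$, and let $\CC$ be a cube of side $\la\ge1$. Then
\begin{align}
\|u\|_{L^p(I\times M)}&\le C|I|^{\gamma/p}\|v\|_{V^2(I;H^\vep)}\le C|I|^{\gamma/p}\|u\|_{Y^\vep(I)},\label{v2}\\
\|P_\CC u\|_{L^p(I\times M)}&\le C|I|^{\gamma/p}\la^\vep\|P_\CC u\|_{Y^0(I)}.\label{cube}
\end{align}
Moreover, for $f\in L^1(I\times M)$,
\begin{equation}\label{dual}
\Big\|\int_a^\cdot S(\cdot,r)f(r)\,dr\Big\|_{Y^\omega(I)}\le C\sup\Big|\int_I\langle f,g\rangle\,dt\Big|,
\end{equation}
where $g$ has finitely many Fourier modes and $\|g\|_{Y^{1/\omega}(I)}\le1$.
\end{Proposition}

\begin{proof}
If $v$ is constant, \eqref{v2} and \eqref{cube} follow from \eqref{torus}, \eqref{lt} and the
definition of the local time. Adding $p$-th powers, we obtain them for step functions
$\sum_k\un_{[t_k,t_{k+1})}\vp_k$, with $(\sum_k\|\vp_k\|^p)^{1/p}$ on the right. Since $p>2$, the
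embedding $V^2\subset U^p$ of \cite[Section 2]{HHK} applies. It states that every
$v\in V^2(I;\mathcal H)$ is a sum of such step functions for which these quantities add up to at
most $C\|v\|_{V^2}$. We use it with $\mathcal H=H^\vep$ and $\mathcal H=P_\CC L^2$. To conclude we
note that $\|v\|_{V^2(I;H^\vep)}\le\|u\|_{Y^\vep(I)}$.

For a scalar function $f$, the quantity $(\sum_k|\int_{t_k}^{t_{k+1}}f|^2)^{1/2}$ equals
$\int f\bar g$ for some $g=\sum_kc_k\un_{[t_k,t_{k+1})}$ with $\sum_k|c_k|^2=1$. Such a $g$ has
bounded $V^2$ norm. Applying this to each mode, and using duality in $\ell^2$, gives \eqref{dual}.
\end{proof}

\section{Proof of Theorem \ref{t1}}

In this section $M$ is a surface and $p=4$. We first construct local solutions.

\begin{Proposition}\label{loc1}
Under Hypothesis \ref{hyp}, each $u_0\in H^1$ gives a unique maximal solution
$u\in C([0,\tau^*);H^1)\cap L^3_{loc}([0,\tau^*);L^\infty)$ of \eqref{mild}. If $\tau^*<\infty$, then
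$\|u(t)\|_{H^1}\to\infty$ as $t\to\tau^*$. The $L^2$ norm is constant, and
\begin{equation}\label{kin}
\|u(t)\|_{H^1}^2=\|u_0\|_{H^1}^2+\mu\int_0^tG(u(r))\,dr .
\end{equation}
\end{Proposition}

\begin{proof}
Let $X=C(I;H^1)\cap L^3(I;L^\infty)$. By H\"older's inequality,
$$
\|F(u)-F(u')\|_{L^1(I;H^1)}\le C|I|^{1/3}\big(\|u\|_X+\|u'\|_X\big)^2\|u-u'\|_X .
$$
With Proposition \ref{pathsurf}, this gives a contraction on any $I=[a,b]\subset[0,T]$ whose length
is small in terms of $\beta$, $T$ and $\|u(a)\|_{H^1}$. Existence, uniqueness and the blow-up
criterion follow. The function $v=e^{-i\beta\Delta}u$ is absolutely continuous in $H^1$, with
$v'=i\mu e^{-i\beta\Delta}F(u)$. Differentiating $\|v\|_2^2$ and $\|\nabla v\|_2^2$ gives the last
two statements.
\end{proof}

Let $\beta$ be a Brownian motion again. The Picard iterates up to time $t$ involve only the path
on $[0,t]$, so $u$ is adapted. By uniqueness, after a stopping time $\tau<\tau^*$ it is the solution
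with datum $u(\tau)$ driven by $\beta_{\tau+\cdot}-\beta_\tau$. It thus has the strong Markov
property.

From now on constants are deterministic and depend only on $M$ and $m=\|u_0\|_2$. For
$N\ge\max(1,\|u_0\|_{H^1})$ we set
$$
\tau_N=\inf\{t<\tau^*:\ \|u(t)\|_{H^1}\ge N\},\qquad \inf\emptyset=\infty .
$$
If $\tau^*$ is finite, then $\tau_N<\tau^*$. The next lemma says that up to $\tau_N$ the nonlinear
solution obeys, in the mean, the same bound as a free wave.

\begin{Lemma}\label{apriori}
For all $T>0$,
$$
\E\int_0^{T\wedge\tau_N}\|u(t)\|_6^3\,dt\le C(T+N^{-2})N^{4/3}.
$$
\end{Lemma}

\begin{proof}
We claim that if $\|\vp\|_2\le m$ and $\|\vp\|_{H^1}\le N$, then
\begin{equation}\label{norms}
[\vp]_N\le C,\qquad [F(\vp)]_N\le CN^2 .
\end{equation}
The first bound follows from $\la\|P_\la\vp\|_2^2\le mN$. The Gagliardo--Nirenberg inequality gives
$\|\vp\|_q\le CN^{1-2/q}$ for $q=6$ and $q=8$. Hence
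$$
\|F(\vp)\|_2\le CN^2,\qquad \|\nabla F(\vp)\|_{4/3}\le3\|\vp\|_8^2\|\nabla\vp\|_2\le CN^{5/2}.
$$
Let $g=P_\la g$ with $\|g\|_2=1$, and put $g_1=(1-\Delta)^{-1}g$. Then $\|g_1\|_2\le\la^{-2}$. By
elliptic regularity, $\|\nabla g_1\|_4\le C\|g_1\|_{H^1}^{1/2}\|g_1\|_{H^2}^{1/2}\le C\la^{-1/2}$.
Integration by parts produces no boundary term for either boundary condition, so
$$
|\langle F(\vp),g\rangle|=|\langle F(\vp),g_1\rangle+\langle\nabla F(\vp),\nabla g_1\rangle|
\le C\la^{-1/2}N^{5/2}.
$$
This proves \eqref{norms}.

Let $I=[a,a+N^{-2}]$. For $t\in I$ with $t\le\tau_N$,
$$
u(t)=S(t,a)\big(\un_{a\le\tau_N}u(a)\big)+i\mu\int_a^tS(t,r)\big(\un_{r\le\tau_N}F(u(r))\big)\,dr .
$$
The functions in parentheses are measurable for $\F_a$ and $\F_r$ respectively. We apply
Minkowski's inequality, Proposition \ref{mean} and \eqref{norms}:
$$
\Big(\E\int_I\un_{t\le\tau_N}\|u(t)\|_6^3\,dt\Big)^{1/3}\le CN^{-2/9}\big(1+|I|N^2\big)\le CN^{-2/9}.
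$$
At most $TN^2+1$ such intervals are needed to cover $[0,T]$.
\end{proof}

We now introduce the corrector. For $L>0$ and $\vp\in H^1$, let
\begin{align*}
Q(\vp)&=\int_\R\sgn(y)\,e^{-|y|/L}\,\Phi(e^{iy\Delta}\vp)\,dy,\\
Z(\vp)&=-2\Phi(\vp)+\frac1L\int_\R e^{-|y|/L}\,\Phi(e^{iy\Delta}\vp)\,dy .
\end{align*}
By \eqref{average}, \eqref{flux} and an integration by parts, for $\vp\in H^2$,
$$
Q(\vp)=\E\int_0^\infty e^{-t/(2L^2)}G(S(t,0)\vp)\,dt .
$$
Thus $Q$ is the phase average of $G$. Unlike $G$, it contains no derivative of $\vp$. Its
differential is
\begin{equation}\label{dQ}
Q'(\vp)f=2\re\int_\R\sgn(y)\,e^{-|y|/L}\langle e^{iy\Delta}f,F(e^{iy\Delta}\vp)\rangle\,dy,
\end{equation}
which is a continuous function of $(\vp,f)\in H^1\times L^2$.

\begin{Lemma}\label{ito}
Let $H(\vp)=\|\vp\|_{H^1}^2+\mu Q(\vp)$ and $\tau=T\wedge\tau_N$. Then
$$
\E H(u(\tau))=H(u_0)+\E\int_0^\tau\Big(\frac\mu{2L^2}Q(u)+Q'(u)\big(iF(u)\big)\Big)dt .
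$$
\end{Lemma}

\begin{proof}
Let $\Pi_n=\sum_{\la\le n}P_\la$. On the finite dimensional range of $\Pi_n$, the function
$(b,\vp)\mapsto Q(e^{ib\Delta}\vp)$ is smooth. Integrating by parts in $y$ and using \eqref{flux},
we find
$$
\partial_bQ(e^{ib\Delta}\vp)=Z(e^{ib\Delta}\vp),\qquad
\partial_b^2Q(e^{ib\Delta}\vp)=\big(L^{-2}Q-2G\big)(e^{ib\Delta}\vp).
$$
Put $u_n=\Pi_nu$. Since $e^{-i\beta\Delta}u_n$ is absolutely continuous, It\^o's formula gives
\begin{align*}
Q(u_n(\tau))-Q(u_n(0))={}&\int_0^\tau Z(u_n)\,d\beta\\
&+\int_0^\tau\Big(\frac{Q(u_n)}{2L^2}-G(u_n)+\mu Q'(u_n)\big(i\Pi_nF(u)\big)\Big)dt .
\end{align*}
Proposition \ref{pathsurf}, applied to $u-u_n$, shows that almost surely $u_n\to u$ in
$C([0,\tau];H^1)\cap L^3(0,\tau;L^\infty)$. In particular $G(u_n)\to G(u)$ in $L^1(0,\tau)$. The
functional $Z$ is continuous on $H^1$ and bounded on the ball of radius $N$. So the formula passes
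to the limit, and the stochastic integral has mean zero.

Multiply the limit formula by $\mu$ and add \eqref{kin}. The terms containing $G$ cancel. The
remaining drift is bounded up to $\tau_N$, and we may take expectations.
\end{proof}

\begin{Proposition}\label{exit}
There are $N_0\ge1$ and $T_0>0$, depending only on $M$ and $m$, such that
$\PP(\tau_N\le T_0)\le1/2$ whenever $N\ge N_0$ and $\|u_0\|_{H^1}\le N/2$.
\end{Proposition}

\begin{proof}
Choose $L=N^{-2/3}$, so that $L\ge1/N$. Let $\|\vp\|_2\le m$ and $\|\vp\|_{H^1}\le N$. We have
$\Phi(\psi)\le\|\psi\|_2\|\psi\|_6^3$ and $\|F(\psi)\|_2=\|\psi\|_6^3$. Therefore Lemma
\ref{window}, \eqref{norms} and \eqref{dQ} give
$$
|Q(\vp)|\le CN^{2/3},\qquad |Q'(\vp)f|\le CN^{2/3}\|f\|_2 .
$$
The drift in Lemma \ref{ito} is then at most $CN^2+CN^{2/3}\|u\|_6^3$. By Lemma \ref{apriori},
$$
N^2\,\PP(\tau_N\le T)\le\E\|u(T\wedge\tau_N)\|_{H^1}^2\le\frac{N^2}4+CN^{2/3}+CTN^2 .
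$$
It remains to take $N_0$ large and $T_0$ small.
\end{proof}

\begin{Remark}
If the exponent $4/3$ in Lemmas \ref{window} and \ref{apriori} is replaced by $\theta$, the two
drift terms have mean size $N^\theta/L$ and $LN^{2\theta}$. Both can be made $O(N^2)$ exactly when
$\theta\le4/3$. The loss caused by the boundary is thus the largest that the argument allows.
\end{Remark}

We finish with an iteration of the kind used in \cite{dBD} and \cite{DT}. Let
$N_1=\max(N_0,2\|u_0\|_{H^1})$ and $\sigma_k=\tau_{2^kN_1}$ for $k\ge0$. Let $\chi_k$ be the
indicator of the event that $\sigma_k=\infty$ or $\sigma_{k+1}>\sigma_k+T_0$. The mass is conserved,
so Proposition \ref{exit} and the strong Markov property give $\E(\chi_k|\F_{\sigma_k})\ge1/2$. The
variable $\chi_k$ is $\F_{\sigma_{k+1}}$-measurable. By the law of large numbers for bounded
martingale differences,
$$
\liminf_{n\to\infty}\frac1n\sum_{k<n}\chi_k\ge\frac12\quad a.s.
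$$
Hence, almost surely, $\sigma_n\ge nT_0/3$ for all large $n$. It follows that $\tau^*=\infty$, and
that for large $n$ we have $\|u(t)\|_{H^1}\le2^nN_1$ on $[0,nT_0/3]$. Theorem \ref{t1} is proved.
\hfill$\square$

\section{Proof of Theorem \ref{t2}}

We fix $T>0$ and work on subintervals $I=[a,b]$ of $[0,T]$. The argument is deterministic, and
constants may depend on $\beta$ and $T$. For $A\ge2$, an \emph{$A$-weight} is a nondecreasing
function $\omega:[1,\infty)\to[1,\infty)$ such that $\omega(2r)\le A\omega(r)$.

\begin{Proposition}\label{loc2}
Let $0<\vep\le1$ and $A\ge2$. There are $c,C>0$ with the following property. If $\vp\in H^\vep$ and
\begin{equation}\label{length}
|I|\le c\,(1+\|\vp\|_{H^\vep})^{-(p-2)/\gamma},
\end{equation}
then the equation has a unique solution $u\in C(I;H^\vep)\cap Y^\vep(I)$ with $u(a)=\vp$. Its $L^2$
norm is constant, and $\|u\|_{Y^\omega(I)}\le C\|\vp\|_{H^\omega}$ for every $A$-weight $\omega$.
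\end{Proposition}

\begin{proof}
Let $f$ be a product of functions $u_1,\dots,u_{p-1}$ or of their conjugates. We claim that
\begin{equation}\label{multi}
\Big\|\int_a^\cdot S(\cdot,r)f(r)\,dr\Big\|_{Y^\omega}
\le C|I|^\gamma\sum_j\|u_j\|_{Y^\omega}\prod_{k\ne j}\|u_k\|_{Y^\vep}.
\end{equation}
We use \eqref{dual}, and decompose $g$ and the $u_j$ into dyadic pieces with frequencies $\la_0$
and $\la_j$. By symmetry we may assume $\la_1\ge\dots\ge\la_{p-1}$. Only terms with
$\la_0\le C\la_1$ contribute. Following \cite{Bo}, we split $P_{\la_0}g$ and $P_{\la_1}u_1$ into
cubes of side $\la_2$. Each cube of one function interacts with boundedly many cubes of the other.
We apply H\"older's inequality, then \eqref{cube} with $\vep/(2p)$ in place of $\vep$, then the
Cauchy--Schwarz inequality in the cubes. Each term is bounded by
$$
C|I|^\gamma\la_2^{\vep/2}\,\|P_{\la_0}g\|_{Y^0}\|P_{\la_1}u_1\|_{Y^0}
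\prod_{k\ge2}\la_k^{-\vep}\|u_k\|_{Y^\vep}.
$$
The terms with $\la_0$ comparable to $\la_1$ are summed by the Cauchy--Schwarz inequality. In the
other terms $\la_1$ is comparable to $\la_2$ and $\omega(\la_0)\le\omega(\la_1)$. For given $\la_2$
there are then $O(1+\log\la_2)$ choices of $(\la_0,\la_1)$, so this sum converges too. This proves
\eqref{multi}.

Taking $\omega(r)=r^\vep$, we obtain a contraction on a ball of $Y^\vep(I)$ under condition
\eqref{length}. Uniqueness outside this ball follows by using shorter intervals. For any
$A$-weight, \eqref{multi} bounds the Picard iterates in $Y^\omega$ by $C\|\vp\|_{H^\omega}$, and the
bound passes to the limit by Fatou's lemma. The Fourier coefficients of $u$ are continuous, so $u$
is continuous in $H^\omega$ whenever this bound is finite.

Let $D$ be a bounded real Fourier multiplier. By \eqref{v2}, $\Pi_nDu\to Du$ in $L^p(I\times M)$,
and $F(u)$ belongs to the dual space. Summing the equations for $|\hat u(t,\xi)|^2$, we therefore
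get
\begin{equation}\label{quad}
\langle Du(b),u(b)\rangle-\langle Du(a),u(a)\rangle=2\mu\int_I\re\langle Du,iF(u)\rangle\,dt .
\end{equation}
The case $D=1$ is the conservation of mass.
\end{proof}

By this proposition, a solution with data in $H^s$ stays in $H^s$ and can be continued as long as
its $H^\vep$ norm is bounded, for some $\vep\le\min(s,1)$. Lipschitz dependence on the data follows
from \eqref{multi} with $\omega(r)=r^s$. It is thus enough to bound some $H^\vep$ norm on $[0,T]$,
and we may assume $0<s\le1/2$. We set
$$
\delta=\min\Big(s,\frac{\alpha\gamma}{2p}\Big),
$$
and fix $\vep>0$ such that
\begin{equation}\label{choice}
p\vep+(p-2)\vep/\gamma\le\delta/2 .
\end{equation}
In particular $\vep\le s/2$.

For $\nu\ge1$ we introduce
$$
R_\nu=(1-\nu^{-2}\Delta)^{-1},\qquad K_\nu(t)=\|\nabla R_\nu u(t)\|_2^2,
$$
and the $2$-weight
$$
\omega_\nu(r)=1+\nu^s\min\big(r/\nu,(r/\nu)^\vep\big).
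$$
The main step is to show that $K_\nu$ varies by much less than its natural size $\nu^{2-2s}$.

\begin{Proposition}\label{almost}
Let $u$ be a solution on $I$ with $\|u\|_{Y^{\omega_\nu}(I)}\le C_0$. Then
$$
|K_\nu(b)-K_\nu(a)|\le C\nu^{2-2s+p\vep-\delta},
$$
where $C$ depends on $C_0$ but not on $\nu$ or $I$.
\end{Proposition}

\begin{proof}
Put $w=R_\nu u$ and $h=u-w=-\nu^{-2}\Delta w$. Comparing the symbols with $\omega_\nu$, we find
\begin{equation}\label{sizes}
\begin{gathered}
\|w\|_{Y^\vep}\le C\nu^\vep,\qquad \|\nabla w\|_{Y^\vep}\le C\nu^{1-s+\vep},\\
\|h\|_{Y^\vep}+\|R_\nu h\|_{Y^\vep}\le C\nu^{-s+\vep}.
\end{gathered}
\end{equation}
By \eqref{v2}, the same bounds hold in $L^p(I\times M)$.

We use \eqref{quad} with $D=-\Delta R_\nu^2$, for which $Du=\nu^2R_\nu h$. We also have
$$
G(w)=2\re\langle\nu^2h,iF(w)\rangle=2\re\big\langle\nu^2R_\nu h,\,i(1-\nu^{-2}\Delta)F(w)\big\rangle .
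$$
Consequently
\begin{equation}\label{split}
K_\nu(b)-K_\nu(a)=\mu\int_IG(w)\,dt+2\mu\nu^2\int_I\re\langle R_\nu h,i\mathcal E\rangle\,dt,
\end{equation}
where $\mathcal E=F(u)-F(w)+\nu^{-2}\Delta F(w)$. We view $F$ as a polynomial map on $\R^2$. The
chain rule and the identity $\Delta w=-\nu^2h$ give
$$
\mathcal E=F(w+h)-F(w)-F'(w)h+\nu^{-2}\sum_jF''(w)(\partial_jw,\partial_jw).
$$
The part linear in $h$ has cancelled, and
$$
|\mathcal E|\le C(|w|+|h|)^{p-3}\big(|h|^2+\nu^{-2}|\nabla w|^2\big).
$$
By H\"older's inequality and \eqref{sizes}, the last term in \eqref{split} is at most
$C\nu^{2-3s+p\vep}$. This is acceptable since $\delta\le s$.

It remains to estimate $\int_IG(w)\,dt$. Split $I$ into $n$ equal intervals $I_k=[t_k,t_{k+1}]$. Let
$v=e^{-i\beta\Delta}w$, and set $\tilde w(t)=e^{i\beta_t\Delta}v(t_k)$ on $I_k$. The squares of the
$2$-variations of $v$ on the $I_k$ add up to at most the square of its $2$-variation on $I$. Hence
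\eqref{v2} gives
$$
\|w-\tilde w\|_{L^p(I\times M)}^p\le Cn^{-\gamma}\sum_k\|v-v(t_k)\|_{V^2(I_k;H^\vep)}^p
\le Cn^{-\gamma}\|w\|_{Y^\vep}^p .
$$
The same holds for $\nabla w$. Now $G(w)$ is a sum of integrals of products of $p-2$ factors $w$ or
$\bar w$ and two first derivatives of $w$ or $\bar w$. By H\"older's inequality and \eqref{sizes},
\begin{equation}\label{freeze}
\int_I|G(w)-G(\tilde w)|\,dt\le Cn^{-\gamma/p}\nu^{2-2s+p\vep}.
\end{equation}

On $I_k$ we average the phases by means of the local time. Let $\phi(y)=\Phi(e^{iy\Delta}v(t_k))$.
Since $v(t_k)\in H^2$, identity \eqref{flux} gives
$$
\int_{I_k}G(\tilde w)\,dt=\int_\R\ell_{I_k}(y)\phi'(y)\,dy .
$$
By \eqref{torus}, \eqref{flux} and \eqref{sizes},
$$
\int_{-B-1}^{B+1}\phi\,dy\le C\nu^{p\vep},\qquad
\int_{-B-1}^{B+1}|\phi'|\,dy\le C\nu^{2-2s+p\vep}.
$$
Let $\rho$ be a mollification of $\ell_{I_k}$ at scale $1/\nu$. It is supported in $[-B-1,B+1]$, and
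Hypothesis \ref{hyp} gives $\|\ell_{I_k}-\rho\|_\infty\le C\nu^{-\alpha}$ and
$\|\rho'\|_\infty\le C\nu^{1-\alpha}$. As $2-2s\ge1$, we obtain
$$
\Big|\int_{I_k}G(\tilde w)\,dt\Big|
=\Big|\int_\R(\ell_{I_k}-\rho)\phi'\,dy-\int_\R\rho'\phi\,dy\Big|\le C\nu^{2-2s+p\vep-\alpha}.
$$
Summing over $k$ and adding \eqref{freeze},
$$
\Big|\int_IG(w)\,dt\Big|\le C\nu^{2-2s+p\vep}\big(n^{-\gamma/p}+n\nu^{-\alpha}\big).
$$
The choice $n=\lceil\nu^{\alpha/2}\rceil$ completes the proof.
\end{proof}

We conclude by a continuity argument. Let $N\ge1$, to be chosen later, and set
$$
\Theta(t)=\sup_{\nu\ge N}\nu^{2s-2}K_\nu(t).
$$
The symbol of $-\Delta R_\nu^2$ is at most $\min(|\xi|^2,\nu^2)\le\nu^{2-2s}|\xi|^{2s}$. So
$\Theta^{1/2}$ is a seminorm of $u(t)$ dominated by its $H^s$ norm. In particular $\Theta$ is
continuous, and $\Theta(0)\le\Theta_0:=\|u_0\|_{H^s}^2$.

Suppose that the solution exists on $[0,T']\subset[0,T]$ and that $\Theta\le\Theta_0+1$ there. In
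what follows, constants do not depend on $N$, $\nu$ or $T'$. The symbol of $-\Delta R_\nu^2$ is at
least $|\xi|^2/4$ for $|\xi|\le\nu$. Together with the conservation of mass, this gives
$$
\sum_{\langle\xi\rangle\le\nu}\langle\xi\rangle^2|\hat u(t,\xi)|^2\le C\nu^{2-2s},
\qquad t\le T',\ \nu\ge N .
$$
Thus $\|P_\la u(t)\|_2\le C\la^{-s}$ for $\la\ge N$. Since $\vep\le s/2$, it follows that
\begin{equation}\label{boot}
\|u(t)\|_{H^\vep}\le CN^\vep,\qquad \|u(t)\|_{H^{\omega_\nu}}\le C\quad\text{for all }\nu\ge N .
\end{equation}
We can then divide $[0,T']$ into at most $CN^{(p-2)\vep/\gamma}$ intervals satisfying
\eqref{length}. On each of them, Proposition \ref{loc2} gives $\|u\|_{Y^{\omega_\nu}}\le C$ for all
$\nu\ge N$. By Proposition \ref{almost} and \eqref{choice},
$$
\Theta(t)\le\Theta_0+CN^{(p-2)\vep/\gamma}N^{p\vep-\delta}\le\Theta_0+CN^{-\delta/2},\qquad t\le T'.
$$
Choose $N$ so that $CN^{-\delta/2}\le1/2$. Then $\Theta$ never reaches $\Theta_0+1$, and
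\eqref{boot} holds as long as the solution exists in $[0,T]$. The solution therefore exists on all
of $[0,T]$. As $T$ is arbitrary, Theorem \ref{t2} is proved. \hfill$\square$

\section{Equation \eqref{eq} as a limit of equations with smooth dispersion}

We prove Theorem \ref{t3} by showing that the solution depends continuously on the path, as in
\cite{Ma}, \cite{dBD} and \cite{DT}. The cubic map $F$ preserves both boundary conditions and is
Lipschitz on bounded subsets of $H^2$. The inequality
$\|\nabla\vp\|_4^2\le C\|\vp\|_\infty\|\vp\|_{H^2}$ also gives
\begin{equation}\label{tame}
\|F(\vp)\|_{H^2}\le C\|\vp\|_\infty^2\|\vp\|_{H^2}.
\end{equation}
For $b\in C([0,T])$, equation \eqref{mild} with $b$ in place of $\beta$ is equivalent to an ordinary
differential equation in $H^2$ for $v=e^{-ib\Delta}u$:
$$
v'=\Psi(b_t,v),\qquad v(0)=e^{-ib_0\Delta}u_0,\qquad
\Psi(y,v)=i\mu e^{-iy\Delta}F(e^{iy\Delta}v).
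$$
The map $\Psi$ is continuous. It is Lipschitz in $v$ on bounded sets, uniformly in $y$. So there is
a unique maximal solution. Let $\mathcal O$ be the set of paths $b$ for which it exists on $[0,T]$.

Let $b\in\mathcal O$, with solution $v$, and let $b^k\to b$ uniformly. The range of $v$ is compact,
so $\Psi(b^k_t,v(t))\to\Psi(b_t,v(t))$ uniformly in $t$. By Gronwall's lemma, $b^k\in\mathcal O$ for
large $k$, and the corresponding solutions converge in $C([0,T];H^2)$. Hence $\mathcal O$ is open,
and $b\mapsto u$ is continuous on $\mathcal O$.

For almost every Brownian path, the $H^2$ solution agrees on its interval of existence with the
solution of Theorem \ref{t1}. The latter belongs to $L^3(0,T;L^\infty)$. By \eqref{tame} and
Gronwall's lemma, the $H^2$ norm cannot blow up on $[0,T]$. So $\mathcal O$ has full Wiener measure.
Since it is open, $\PP(A_k)=\PP(\beta^k\in\mathcal O)\to1$. The continuous mapping theorem gives the
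convergence in distribution. \hfill$\square$

\end{document}
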